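# A blow-up of projective space with no Kähler metric of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yau asked whether a projective manifold obtained by blowing up a manifold of positive holomorphic sectional curvature along a subvariety again carries a Kähler metric with that property. We show that the answer is no in every dimension $n\ge3$. There is a reduced, irreducible, singular subvariety of $\mathbb P^n$ whose blow-up is smooth and has no Kähler metric even of nonnegative scalar curvature. The blow-up does have Kähler metrics of positive total scalar curvature.

## 1. Introduction

We work over $\mathbb C$ and write HSC for holomorphic sectional curvature. A compact Kähler manifold with $\mathrm{HSC}>0$ is projective and rationally connected. Heier and Wong [HW] proved this in the projective case, and Yang [Ya1] proved it in general using RC-positivity. Yang's rigidity theorems [Ya2] give further restrictions on such manifolds. The existence problem is much less understood. It includes the following question.

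**Problem** (Yau [Y, Problem 67]). If a projective manifold is obtained by blowing up a projective manifold with $\mathrm{HSC}>0$ along a subvariety, does it still carry a Kähler metric with $\mathrm{HSC}>0$?

By Berger's averaging formula, $\mathrm{HSC}\ge0$ implies that the scalar curvature satisfies $\mathrm{Scal}\ge0$, and likewise for strict inequalities. The best previous results are these.

* Zhang [Zh] answered Yau's question positively for surfaces and for iterated point blow-ups of projective toric manifolds.
* Qing, Sun and Zhou [QSZ] proved that every rationally connected manifold has uniformly RC-positive tangent bundle.
* The existence of a Kähler metric with $\mathrm{Scal}>0$ is preserved by blowing up points (Hitchin [Hi], Brown [Br]) and submanifolds (Miao–Yang [MY]).
* Sha and Wang [SW] disproved a conjecture of Yang and Brown by constructing uniruled manifolds of each dimension $n\ge3$ on which every Kähler metric has negative total scalar curvature.
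* Sha [Sh1, Sh2] related $\mathrm{Scal}>0$ in a given Kähler class to a stability condition. He found individual classes of positive total scalar curvature that contain no such metric.

Total scalar curvature cannot decide Yau's problem. On a manifold mapping birationally onto $\mathbb P^n$, it is positive in all Kähler classes near the hyperplane class.

**Theorem.** *Let $n\ge3$ and $p\in\mathbb P^n$.*

**(a)** *There is a projective manifold $X$ with a birational morphism $X\to\mathbb P^n$, an isomorphism over $\mathbb P^n\setminus\{p\}$, such that $X$ has no Kähler metric with $\mathrm{Scal}\ge0$.*

**(b)** *There is a reduced irreducible subvariety $Z\subset\mathbb P^n$ of codimension two such that $\mathrm{Bl}_Z\mathbb P^n$ is smooth and has no Kähler metric with $\mathrm{Scal}\ge0$. For $n=3$, $Z$ is a curve with a single singular point.*

**Corollary.** *In every dimension $n\ge3$:*

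1. *Yau's problem has a negative answer.*
2. *There is a rational manifold that has Kähler metrics of positive total scalar curvature, but has no Kähler metric with $\mathrm{Scal}>0$ in any class.*
3. *The existence of a Kähler metric with $\mathrm{Scal}>0$ is not preserved by smooth blow-downs between projective manifolds.*

For (3), our $X$ is a smooth blow-down of a manifold obtained from $\mathbb P^n$ by blowing up submanifolds, and [Hi, MY] apply to the latter.

The bound $n\ge3$ is sharp by [Zh, Br]. By [MY], the centre in (b) has to be singular. We do not settle the variant of Yau's problem with smooth centres, and we make no claim about non-Kähler metrics.

**Method.** We produce an exceptional divisor with very ample conormal bundle $\mathcal N^*$ whose canonical class has positive $\mathcal N^*$-degree. Such a divisor destabilizes the classes in which it is small relative to its normal width. This is the mechanism of Ross–Thomas [RT] and Odaka [Od]. We then perform an inverse flip, in the spirit of the examples of Hironaka and Francia, which forces the divisor to be small in every Kähler class.

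**Conventions.** Divisors and classes are pulled back without change of notation. Curves are irreducible. We use three standard facts from [La].

* *Fujita vanishing.* If $D$ is ample and $\mathcal F$ is coherent, then for large $t$ the sheaf $\mathcal F(tD+D')$ has no higher cohomology for any nef $D'$.
* *Siu's criterion.* If $D,D'$ are nef on an $e$-fold and $D^e>eD^{e-1}D'$, then $D-D'$ is big.
* *Khovanskii–Teissier.* For nef $D,D'$ on an $n$-fold, the sequence $D^iD'^{\,n-i}$ is log-concave.

## 2. A numerical obstruction

Let $\nu:Y\to X$ be a birational morphism of projective $n$-dimensional manifolds. For a class $\alpha$ on $X$ and divisors $\Delta,B$ on $Y$, put
$$\alpha_s=\alpha-s\Delta,\qquad \Pi_s=\sum_{a=0}^{n-2}\alpha_s^a\,\alpha^{n-2-a},$$
and
$$
\begin{aligned}
F_B(\alpha,\Delta)&=\int_0^1(K_Y+B)\cdot\alpha_s^{n-1}\,ds-K_Y\cdot\alpha^{n-1}\\
&=B\cdot\alpha^{n-1}-\int_0^1s\,(K_Y+B)\cdot\Delta\cdot\Pi_s\,ds .
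\end{aligned}\tag{2.1}
$$

**Proposition 2.1.** *Let $\alpha$ be an ample rational class containing a Kähler metric $\omega$ with $\mathrm{Scal}\ge0$. Let $\Delta\ge0$ be a $\mathbb Q$-divisor with $\alpha-\Delta$ nef. Let $B\ge0$ be an integral divisor whose support contains $\operatorname{Supp}\Delta$ and the exceptional locus of $\nu$. Then $F_B(\alpha,\Delta)\ge0$.*

This is a slope inequality in the spirit of [RT, Sh1]. We prove it by Donaldson's Bergman kernel method [Do].

*Proof.* Choose an effective exceptional $\mathbb Q$-divisor $E$ with $\alpha-E$ ample. Replacing $\Delta$ by $(1-\delta)\Delta+\delta E$ and letting $\delta\to0$, we may assume that $\alpha-\Delta$ is ample. Since $\alpha_s$ is nef, it suffices to treat $B=\Delta_{\rm red}$. After scaling, $\Delta$ is integral and $\omega$ is the curvature of a Hermitian line bundle $L$. Put
$$e=\int_0^1(\alpha^n-\alpha_s^n)\,ds=\int_0^1n(1-s)\,\Delta\cdot\alpha_s^{n-1}\,ds .$$

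Filter $H^0(X,kL)$ by $V_t=H^0(Y,kL-\lceil t\Delta\rceil)$ for $0\le t\le k$. Choose an $L^2(\omega^n/n!)$-orthonormal basis $(\sigma_i)$ adapted to this filtration, and put
$$w_i=k-\max\{t\le k:\sigma_i\in V_t\}\in[0,k].$$
Then $\sum w_i=\int_0^k(\dim V_0-\dim V_t)\,dt$. We estimate this sum in two ways.

*Riemann–Roch.* Write
$$kL-\lceil t\Delta\rceil=\lfloor t\rfloor(L-\Delta)+(k-\lfloor t\rfloor)L-\lceil\{t\}\Delta\rceil .$$
By Fujita vanishing, its higher cohomology vanishes for $t\ge t_0$, with $t_0$ independent of $k$. The interval $[0,t_0]$ contributes $O(k^{n-1})$. The divisor $\lceil t\Delta\rceil-t\Delta$ is periodic in $t$ with mean $B/2$. Hence
$$\sum w_i=\frac{k^{n+1}}{n!}\,e+\frac{k^n}{2(n-1)!}\,F_B(\alpha,\Delta)+O(k^{n-1}).\tag{2.2}$$

*The Bergman kernel.* Put $\varphi_t=\log\sum e^{-tw_i}|\sigma_i|^2$ and $f=-\dot\varphi_0$, so that $0\le f\le k$. By [Ze, Lu], there is a constant $c>0$ such that
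$$\sum|\sigma_i|^2=k^n+c\,\mathrm{Scal}\,k^{n-1}+O(k^{n-2})\quad\text{in }C^2 .$$
Thus $\sum|\sigma_i|^2\ge k^n-O(k^{n-2})$, while $(k\omega+dd^c\varphi_0)^n=(k^n+O(k^{n-2}))\omega^n$. It follows that
$$\sum w_i=\int f\sum|\sigma_i|^2\,\frac{\omega^n}{n!}\ \ge\ \frac1{n!}\int f\,(k\omega+dd^c\varphi_0)^n-O(k^{n-1}).\tag{2.3}$$

Let $\mathcal E$ be the Monge–Ampère energy on smooth $k\omega$-plurisubharmonic functions on $Y$. Its derivative is $\int\dot\varphi\,(k\omega+dd^c\varphi)^n$. It is increasing, and $t\mapsto\mathcal E(\varphi_t)$ is convex.

Give $\mathcal O(\Delta)$ a metric whose curvature $\theta$ satisfies $\omega-\theta>0$. Let $u=\log|s_\Delta|^2$, where $s_\Delta$ is the canonical section. Then $\psi_t=\log(e^{-t}+e^u)$ is smooth and $\omega$-plurisubharmonic. Since $|\sigma_i|^2\le C_k e^{(k-w_i)u}$, we have $\varphi_t\le k\psi_t+C_k'$.

Put $y=e^u/(e^{-t}+e^u)$. Then $\dot\psi_t=y-1$, and off $\Delta$ we have $\omega+dd^c\psi_t=\omega-y\theta+dy\wedge d^cu$. The smooth form
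$$\Phi=\int_0^y n(1-s)(\omega-s\theta)^{n-1}\,ds$$
vanishes on $\Delta$. By Stokes' theorem and $dd^cu=[\Delta]-\theta$,
$$\int(1-y)(\omega+dd^c\psi_t)^n=\int(1-y)(\omega-y\theta)^n+\int\Phi\wedge\theta .$$
As $t\to\infty$, we have $y\to1$ almost everywhere, so the right side tends to $e$. Convexity and monotonicity now give
$$-\int f\,(k\omega+dd^c\varphi_0)^n\le\lim_{t\to\infty}\frac{\mathcal E(\varphi_t)}t\le\lim_{t\to\infty}\frac{\mathcal E(k\psi_t)}t=-k^{n+1}e .$$
Insert this into (2.3), compare with (2.2), and let $k\to\infty$. ∎

**Remark 2.2.** Suppose a rational manifold has a Kähler metric with $\mathrm{Scal}\ge0$. The metric is not Ricci-flat, so a short Kähler–Ricci flow makes $\mathrm{Scal}>0$. This condition is open and $h^{2,0}=0$, so we may then perturb to a rational class. It therefore suffices to exclude $\mathrm{Scal}>0$ in ample rational classes.

## 3. Construction of $X$

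### 3.1. The divisor $G$

Blow up $p=[1:0:\dots:0]$, with exceptional divisor $P\cong\mathbb P^{n-1}$. Let $H$ be the hyperplane class and put $h=H-P$. The class $h$ defines the projection from $p$.

Choose $d$ so large that
$$\kappa:=(n-2)d^{n-1}-n(d+1)^{n-2}>n(n-2)(d+1).\tag{3.1}$$
Let $p_j\in P$ be the $d^{n-1}$ common zeros of general forms $g_1,\dots,g_{n-1}$ of degree $d$ in $x_1,\dots,x_n$. Blow up these points to obtain $W$, with exceptional divisors $P_j$.

Let $G=P-\sum P_j$ be the strict transform of $P$. Let $C_j$ be the strict transform of the line through $p$ in the direction $p_j$. Each $C_j$ is disjoint from $G$. Put
$$A=H+(d+1)h-\sum P_j .$$
Since $K_G=\big(-nh+(n-2)\sum P_j\big)|_G$, we have
$$K_G\cdot(A|_G)^{n-2}=\kappa .$$

The system $|A-h|$ is base point free, as one sees from the sections $x_0g_a$ and the forms of degree $d+1$ in $x_1,\dots,x_n$. So $|A|$ is base point free, and any curve it contracts lies in a fibre of the projection. Inspection of these fibres shows that the contracted curves are exactly the $C_j$.

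Consequently $A$ is big and $A+H$ is ample. Moreover, for ample $A'$ and large $t$, the divisor $tA-A'$ is globally generated off $\bigcup C_j$. So there is a constant $c_0$ such that
$$|\gamma\cdot C|\le c_0\|\gamma\|\,A\cdot C\quad\text{for all }\gamma\in N^1(W)\text{ and all curves }C\notin\{C_j\}.\tag{3.2}$$

### 3.2. Making the normal bundle negative

Fix a line $\ell\subset P$ avoiding the $p_j$, regarded as a curve in $G$. Fix distinct points $q_1,q_2\in\ell$. Let $N$ be a large integer, so that in particular $N(A+H)-G$ is very ample.

Let $\Gamma$ be the intersection of $G$ with a general member of $|N(A+H)|$ through $q_1,q_2$. It is smooth and connected, and it does not contain $\ell$.

Let $W'=\mathrm{Bl}_\Gamma W$, with exceptional divisor $E_0$. The strict transform $G'=G-E_0$ is isomorphic to $G$, and we regard $\ell,q_1,q_2$ as lying in $G'$.

Let $U=\mathrm{Bl}_{q_1,q_2}W'$, with exceptional divisors $Q_1,Q_2$, and put $G''=G'-Q_1-Q_2$. The strict transform of $\ell$, still written $\ell$, satisfies
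$$\mathcal N_{\ell/G''}=\mathcal O(-1)^{\oplus(n-2)},\qquad G''\cdot\ell=-m,\qquad m=N(d+1)+3 .$$
The normal sequence splits, so $\mathcal N_{\ell/U}=\mathcal O(-1)^{\oplus(n-2)}\oplus\mathcal O(-m)$.

**Lemma 3.1.** *There is a morphism $U\to U_0$ to a projective variety that contracts $\ell$ and no other curve.*

*Proof.* Put $\Lambda=N(A+H)-E_0=(N(A+H)-G)+G'$. The hypersurface defining $\Gamma$ gives a section of $\Lambda$ with no zeros on $G'$. Hence $\Lambda$ is base point free and contracts exactly the curves in $G'$.

Multiply this section by the quadrics of $\mathbb P^{n-1}$ through $q_1,q_2$. Together with the sections of $2h+\Lambda$ vanishing on $G'$, these products generate the ideal of $\{q_1,q_2\}$ in $W'$. So $2h+\Lambda-Q_1-Q_2$ is base point free on $U$.

Therefore $\Theta=2h+2\Lambda-Q_1-Q_2$ is base point free, and the curves it contracts lie in $G''\cup Q_1\cup Q_2$. It is ample on each $Q_i$. On $G''$ it equals $(h-Q_1)+(h-Q_2)$. So it contracts exactly $\ell$ and the curves in the $P_j\cap G''$.

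The divisor $-\sum P_j$ is trivial near $\ell$ and ample on each $P_j\cap G''$. Thus $t\Theta-\sum P_j$ is semiample for large $t$ and contracts only $\ell$. ∎

### 3.3. The inverse flip

Blow up $\ell\subset U$, with exceptional divisor $E_1$. The strict transform of $G''$ is $\mathrm{Bl}_\ell G''$. It meets $E_1$ transversally along $S=\ell\times\mathbb P^{n-3}$.

For $i=1,\dots,m-1$, blow up the intersection of $E_i$ with the strict transform of $G''$, and call the new exceptional divisor $E_{i+1}$. Each of these centres is a copy of $S$. Call the resulting manifold $Y$.

On $Y$, the symbols $E_1,\dots,E_m$ denote prime divisors. Their total transforms from the stage at which they were created are $E_i^*=E_i+\dots+E_m$. Let $\tilde G\subset Y$ be the strict transform of $G$. As a variety, $\tilde G\cong\mathrm{Bl}_\ell G''$ is independent of $N$. We have $E_i^*|_{\tilde G}=S$ and
$$G=\tilde G+E_0+Q_1+Q_2+\sum_{i=1}^mE_i^*,\tag{3.3}$$
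$$K_Y+\tilde G=K_W+G+(n-2)(Q_1+Q_2)+(n-3)E_1^*.\tag{3.4}$$

After $i$ of these blow-ups, the strict transform of $G''$ and the divisor $E_i$ have degrees $i-m$ and $-1$ on $\ell\times\{\mathrm{pt}\}\subset S$. So, for $i\ge2$, the divisor $E_i$ is a split $\mathbb P^1$-bundle over $S$. Over $\ell\times\{\mathrm{pt}\}$ it is the Hirzebruch surface $\mathbb F_{m-i}$. Also $E_1=\mathbb P(\mathcal N_{\ell/U})$.

We name the following curves:

* $e_i$ is a line in a fibre of the bundle $E_i$;
* $r_i$, for $1\le i<m$, is a copy of $\ell\times\{\mathrm{pt}\}$ in $E_i\cap E_{i+1}$;
* $r_m$ is such a copy in $E_m\cap\tilde G$;
* $r_0\subset E_1$ is the section given by the subbundle $\mathcal O(-m)$.

Then
$$r_{i-1}\equiv r_i+(m-i)e_i\qquad(1\le i\le m).\tag{3.5}$$
The curve $r_{i-1}$ has nef normal bundle in $E_i$, so its deformations cover a dense subset of $E_i$. Finally $E_m\cong\mathbb P^1\times T$, where $T$ is a $\mathbb P^1$-bundle over $\mathbb P^{n-3}$. Here $r_m=\mathbb P^1\times\{\mathrm{pt}\}$ and $E_m\cdot r_m=K_Y\cdot r_m=-1$.

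**Lemma 3.2.** *There is a projective manifold $X\supset T$ such that $Y=\mathrm{Bl}_TX$, with exceptional divisor $E_m$.*

*Proof.* The curves contracted by $Y\to U_0$ lie in $E_1,\dots,E_m$, which are toric varieties. A torus-invariant curve in $E_i$ is either contracted in $U$ or is of type $r_{i-1}$ or $r_i$. By (3.5), the cone $\overline{NE}(Y/U_0)$ is generated by $r_m$ and finitely many curves contracted in $U$.

Take a $\mathbb Q$-divisor that is ample over $U$. Add a class from $U$ so that its degree on $r_m$ is zero. This divisor shows that $r_m$ spans an extremal ray. The ray is $K_Y$-negative, so it has a contraction $Y\to X$ with $X$ normal and projective [KM, Theorem 3.25].

Every curve in the ray lies in $E_m$, because $E_m\cdot r_m<0$. On $E_m$ our supporting divisor is the pullback of an ample class from $T$. So the contracted curves are exactly the $\mathbb P^1\times\{\mathrm{pt}\}$.

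By the Fujiki–Nakano criterion [FN], a divisor which is a $\mathbb P^1$-bundle with normal degree $-1$ on the fibres blows down smoothly. Hence $X$ is smooth. ∎

The contracted curves lie over $p$. We therefore obtain a morphism $X\to\mathbb P^n$ which is an isomorphism away from $p$.

## 4. Every ample class on $X$ is obstructed

Let $\alpha$ be a nef class on $X$. On $Y$, write it as
$$\alpha=\varepsilon(NA-E_0)+\lambda H+xh-\sum_jy_jP_j-u_1Q_1-u_2Q_2-\sum_{i=1}^mv_iE_i^*,\tag{4.1}$$
and put $v=\sum v_i$. Since $NA-E_0$ and $H$ are trivial on $\tilde G$,
$$\alpha|_{\tilde G}=xh-\sum y_jP_j-u_1Q_1-u_2Q_2-vS.\tag{4.2}$$

**Lemma 4.1.** *We have*
$$v_1\ge\dots\ge v_m\ge0,\qquad v\le u_i\le\varepsilon,\qquad 0\le y_j\le x\le2\varepsilon,\qquad \lambda\ge y_j .$$

*Proof.* We evaluate $\alpha$ on curves.

* On $e_i$ its degree is $v_i-v_{i+1}$, where $v_{m+1}=0$.
* On the strict transform of the fibre of $E_0\to\Gamma$ through $q_i$, it is $\varepsilon-u_i$.
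* On the strict transform of a line of $Q_i\cap G''$ meeting $\ell$, it is $u_i-v$.
* On a general line of $P_j\cap G$, it is $y_j$.
* On the strict transform of a general line of $P$ through $p_j$, it is at most $x-y_j$.
* On $C_j$, it is $\lambda-y_j$.

Finally, $r_m$ is contracted in $X$, so $0=\alpha\cdot r_m=x-u_1-u_2+v$. Hence $x\le2\varepsilon$. ∎

The last inequality is the purpose of the inverse flip. If $\varepsilon=0$, then $\alpha$ is a multiple of $H$. We call a nef class *normalized* if $\varepsilon=1$. For normalized classes, (4.2) is bounded independently of $N$.

For normalized $\alpha$, define
$$\Delta=\tilde G+\sum_{i=1}^2(1-u_i)Q_i+\sum_{i=1}^m(1-v_i)E_i^*,\qquad B=\tilde G+Q_1+Q_2+E_1^* .$$
Lemma 4.1 gives $\Delta\ge\tilde G$.

**Proposition 4.2.** *If $N$ is large, then every normalized $\alpha$ satisfies:*

1. *$\alpha-\Delta-A$ is nef;*
2. *$\alpha-H$ is pseudoeffective;*
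3. *$F_B(\alpha,\Delta)\le-2$.*

*Proof.* All implied constants are independent of $N$ and $\alpha$. By (3.3),
$$\alpha_1=\alpha-\Delta=NA+\lambda H+\Big(xh-\sum y_jP_j-G\Big).\tag{4.3}$$
This class comes from $W$, and the bracket is bounded. For large $N$, (3.2) shows that $\alpha_1-A$ is nonnegative on every curve other than the $C_j$. On $C_j$ its degree is $\lambda-y_j\ge0$. This proves (1). Statement (2) follows from (4.3) because $A$ is big.

By (3.4), we have $K_Y+B=K_W+G+R$, where $R=(n-1)(Q_1+Q_2)+(n-2)E_1^*$. Thus
$$F_B(\alpha,\Delta)=(B-R)\cdot\alpha^{n-1}+\int_0^1R\cdot\alpha_s^{n-1}ds-\int_0^1s\,(K_W+G)\cdot\Delta\cdot\Pi_s\,ds.\tag{4.4}$$

We first record an identity. For $i\ge1$ the divisor $E_i$ maps to the curve $\ell\subset U$, so the product of two classes from $U$ vanishes on it. Put $V=\sum v_iE_i^*$. Since $\tilde G+\sum E_i^*=G''$ comes from $U$,
$$h\cdot\sum_iE_i^*\cdot\alpha^{n-2}=h\cdot\sum_iE_i^*\cdot(-V)^{n-2}=-h\cdot\tilde G\cdot(-V)^{n-2}=v^{n-2}\le1.\tag{4.5}$$
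The last equality uses $V|_{\tilde G}=vS$ and $h\cdot S^{n-2}=(-1)^{n-3}$ on $\tilde G$. Also, in any product containing $h\cdot E_i$, we may replace $\alpha_s=(1-s)\alpha+s\alpha_1$ by $(1-s)\alpha$.

*First term of (4.4).* Since $B-R\le\tilde G$, this term is at most $\tilde G\cdot\alpha^{n-1}$, which is $O(1)$ by (4.2).

*Second term.* On $Q_i$ the class $\alpha_1$ is trivial. The nef class $\alpha|_{Q_i}$ is $u_i$ times the hyperplane class minus an effective divisor. So $Q_i\cdot\alpha_s^{n-1}\le1$.

By (3.5), $\alpha\cdot r_{i-1}\le mv_1\le m$. By (4.3), $\alpha_1\cdot r_{i-1}=N(d+1)+x+1\le m$. Thus $\alpha_s-mh$ has nonpositive degree on a covering family of curves of $E_i$, and so it is not big on $E_i$. Siu's criterion gives
$$E_i\cdot\alpha_s^{n-1}\le(n-1)m(1-s)^{n-2}\,h\cdot E_i\cdot\alpha^{n-2}.$$
Sum over $i$, apply (4.5), and integrate in $s$. The second term is at most $(n-2)m+O(1)$.

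*Third term.* The class $K_W+G$ is trivial on each $Q_i$. On each $E_i$ it is numerically $-nh$. By (4.5), these components of $\Delta$ contribute $O(1)$ in total.

On $\tilde G$, the class $K_W+G$ is the pullback of $K_G$, while $\alpha=O(1)$ and $\alpha_s=sNA+O(1)$. Therefore
$$(K_W+G)\cdot\tilde G\cdot\Pi_s=\kappa\,(sN)^{n-2}+O(N^{n-3}).$$

Altogether,
$$F_B(\alpha,\Delta)\le-\frac\kappa nN^{n-2}+(n-2)(d+1)N+O(N^{n-3}).$$
By (3.1), this tends to $-\infty$ as $N\to\infty$, including when $n=3$. ∎

**Proof of Theorem (a).** Fix $N$ as in Proposition 4.2. Every ample rational class on $X$ has a normalized multiple. By Propositions 2.1 and 4.2, it contains no metric with $\mathrm{Scal}\ge0$. Now apply Remark 2.2. ∎

## 5. A reduced irreducible centre

From now on $N$ and $X$ are fixed. For normalized $\alpha$, the class $\alpha-\lambda H$ lies in a bounded set. If $B$ and $\Delta$ lie over $p$, the second line of (2.1) shows that $F_B(\alpha,\Delta)$ is independent of $\lambda$.

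Fix a very ample divisor $L$ on $X$. We first show that the obstruction leaves room for a small perturbation.

**Lemma 5.1.** *There are $\delta>0$, a smooth projective modification $Y^+\to Y$ over $p$, and a reduced divisor $B^+$ over $p$ containing the exceptional locus of $Y^+\to X$, with the following property. For every normalized rational $\alpha$, there is a $\mathbb Q$-divisor $\Delta^+\ge0$ supported on $B^+$, with uniformly bounded coefficients, such that:*

* *$F_{B^+}(\alpha,\Delta^+)\le-1$;*
* *$\alpha-\Delta^+-\delta L$ is nonnegative on every curve other than the $C_j$.*

*Proof.* The divisor $\tilde G$ is relatively ample over $W\setminus\ell$. Choose an integer $a>0$ such that $a\tilde G-L$ is relatively generated there. Let $Y^+\to Y$ principalize its relative base ideal over $W$, without modifying the complement of the base locus. Let $D$ be the resulting divisor. Then $a\tilde G-L-D+A'$ is nef for some ample $A'$ on $W$.

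The preimage of $\ell$ in $Y$ is contained in the union of $B$ and finitely many curves. Let $B^+$ be the strict transform of $B$ plus all exceptional divisors of $Y^+\to Y$. Then $D$ is supported on $B^+$. The projection formula gives $F_{B^+}(\alpha,\Delta)=F_B(\alpha,\Delta)$.

Put $\Delta^+=\Delta-\delta(a\tilde G-D)$, with $\delta>0$ small and rational. It is effective because $\Delta\ge\tilde G$. The bound on $F_{B^+}$ follows by uniform continuity. Finally,
$$\alpha-\Delta^+-\delta L=(\alpha-\Delta-A)+(A-\delta A')+\delta(a\tilde G-L-D+A').$$
Apply Proposition 4.2(1) and (3.2). ∎

### 5.1. The subvariety $Z$

Let $k>2n$, and let $M$ be a general $k\times(k+1)$ matrix of sections of $L$. Define
$$\hat X=\{(z,w)\in X\times\mathbb P^k:M(z)w=0\},\qquad \hat Y=\hat X\times_XY^+ .$$
Both are smooth of dimension $n$ by Bertini's theorem. Their fibres over $X$ and $Y^+$ are nonempty linear spaces, generically points. So they are irreducible and birational to $X$.

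The locus where $M$ has rank $k-i$ has codimension at least $i(i+1)$ in any subvariety fixed in advance. We may therefore assume that $M$ has full rank along each $C_j$. We may also assume that no exceptional divisor of $\hat Y\to Y^+$ or of $\hat X\to X$ lies over $p$.

Let $\eta$ be the hyperplane class of $\mathbb P^k$, and put $J=kL-\eta$. By adjunction, $J$ is the relative canonical class of both $\hat X\to X$ and $\hat Y\to Y^+$. It is thus represented by an effective exceptional divisor.

The class of $\hat X$ in $X\times\mathbb P^k$ is $(L+\eta)^k$, so $\eta^i$ pushes forward to $\binom kiL^i$. Hence, under push-forward to $X$, and likewise to $Y^+$,
$$J\mapsto0,\qquad J^2\mapsto-\tbinom{k+1}2L^2,\qquad J^i\mapsto O(k^i)\,L^i.\tag{5.1}$$
Since $n\ge3$, the Lefschetz theorem gives $N^1(\hat X)=N^1(X)\oplus\mathbb RJ$.

**Lemma 5.2.** *We have $\hat X=\mathrm{Bl}_Z\mathbb P^n$ for a reduced irreducible $Z$ of codimension two. If $n=3$, then $Z$ is smooth away from $p$.*

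*Proof.* By Hartogs' theorem, the entries of $M$ are homogeneous forms of a common degree on $\mathbb P^n$. Let $Z$ be the scheme defined by the maximal minors.

Away from $p$, the scheme $Z$ has codimension two and is smooth where $M$ has rank $k-1$. For $n=3$ this covers all of $Z\setminus\{p\}$. A scheme of maximal minors with the expected codimension is Cohen–Macaulay of pure dimension [EN]. Since $Z$ is generically smooth, it is reduced.

The morphism $\hat X\to X$ has relative Picard number one, so it has exactly one exceptional divisor. The image of this divisor is the degeneracy locus of $M$ in $X$. Hence $Z$ is irreducible.

For fixed $w\in\mathbb P^k$, the vanishing of $Mw$ on a length-two subscheme of $X$ imposes $2k$ conditions on $M$. Such pairs depend on $k+2n<2k$ parameters. So no fibre of $\hat X\to\mathbb P^k$ contains a length-two subscheme, and this map is a closed embedding.

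Therefore $\hat X$ embeds in $\mathbb P^n\times\mathbb P^k$ as the closure of the graph of the signed maximal minors. This closure is $\mathrm{Bl}_Z\mathbb P^n$. ∎

### 5.2. Proof of Theorem (b)

Suppose an ample rational class $\hat\alpha=\alpha-bJ$ on $\hat X$ contains a metric with $\mathrm{Scal}>0$. We derive a contradiction for large $k$. All constants below are independent of $k$, $M$ and $\hat\alpha$.

Evaluating on a line contracted by $\hat X\to X$ gives $b>0$. Ampleness is open in families, so $\alpha-bJ$ remains ample for a general deformation of $M$. Any given curve of $X$ misses the degeneracy locus of a general matrix. Hence $\alpha$ is positive on every curve of $X$. After scaling, $\alpha$ is normalized. We will use the decomposition
$$\hat\alpha=b\eta+(\alpha-kbL).\tag{5.2}$$

**Step 1: $kb=O(1)$.** Put $\tau=P\cdot L^2\cdot h^{n-3}$. It is positive, because $L$ and $h$ are nef on $Y$ and big on $\tilde G$. By (5.1), on $\hat Y$ we have
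$$0\le P\cdot\hat\alpha^2\cdot h^{n-3}=P\cdot\alpha^2\cdot h^{n-3}-b^2\tbinom{k+1}2\tau .$$
The first term on the right is independent of $\lambda$, hence bounded. This proves the claim.

Now let $D,B'$ be effective divisors on $Y^+$ lying over $p$, with bounded coefficients. Suppose their pullbacks satisfy the hypotheses of Proposition 2.1 for $\hat Y\to\hat X$ and $\hat\alpha$. Use $K_{\hat Y}=K_{Y^+}+J$ in the second line of (2.1), and apply (5.1). This gives
$$0\le\int_0^1s\,J\cdot D\cdot\hat\Pi_s\,ds\ \le\ F_{B'}(\alpha,D)+O(kb).\tag{5.3}$$
Here $\hat\Pi_s$ is formed from $\hat\alpha$ and $D$, and $F_{B'}$ is computed on $Y^+$. The first inequality holds because $J$ and $D$ are effective and have no common component.

**Step 2: $k^2b=O(1)$ if $\lambda\ge\lambda_0$, for a large constant $\lambda_0$.** We first check that $\hat\alpha-P$ is nef on $\hat Y$. On curves over $p$ it equals $\hat\alpha+h$, which is nonnegative.

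Let $C\subset Y^+$ be a curve not lying over $p$. Every prime divisor $E$ over $p$ satisfies
$$0\le E\cdot C\le P\cdot C\le H\cdot C .$$
These divisors and $H$ span $N^1(Y^+)$. By Step 1, $\alpha-kbL-P$ is $\lambda H$ plus a bounded class. It is therefore nonnegative on $C$ once $\lambda\ge\lambda_0$. Nefness follows from (5.2).

Apply (5.3) with $D=B'=P$. The right side is bounded. On $P$ we have $\hat\alpha-sP\equiv\hat\alpha+sh$, so
$$J\cdot P\cdot\hat\Pi_s\ \ge\ s^{n-3}\,J\cdot P\cdot\hat\alpha\cdot h^{n-3}=s^{n-3}\,b\tbinom{k+1}2\tau .$$
Hence $k^2b=O(1)$.

**Step 3: $k^2b=O(1)$ if $\lambda\le\lambda_0$.** Now $\alpha$ is bounded and nef, so $\alpha^n\le c_1\,L^2\alpha^{n-2}$ for a constant $c_1$. Put $a_i=\hat\alpha^i\alpha^{n-i}>0$. By (5.1),
$$a_1=\alpha^n,\qquad a_2=\alpha^n-b^2\tbinom{k+1}2L^2\alpha^{n-2}.$$
Log-concavity gives $a_n/a_{n-1}\le a_2/a_1\le1-c_2k^2b^2$ for a constant $c_2>0$. Since $\alpha-H$ is pseudoeffective,
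$$b\,J\cdot\hat\alpha^{n-1}=a_{n-1}-a_n\ \ge\ c_2k^2b^2\,H\cdot\hat\alpha^{n-1}.$$

On the other hand, the total scalar curvature is positive, so $K_{\hat X}\cdot\hat\alpha^{n-1}<0$. The class $K_{\hat X}+(n+1)H-J=K_{X/\mathbb P^n}$ is effective. Hence $J\cdot\hat\alpha^{n-1}<(n+1)H\cdot\hat\alpha^{n-1}$. It follows that $c_2k^2b<n+1$.

**Step 4: the contradiction.** By Steps 2 and 3, $kb=O(1/k)$. For large $k$ we therefore have $kb\le\delta$.

By Lemma 5.1 and (5.2), the class $\hat\alpha-\Delta^+$ is nonnegative on every curve other than the $C_j$. Each $C_j$ is disjoint from $\Delta^+$, so the class is nonnegative on these curves too. Thus it is nef.

Now (5.3), with $D=\Delta^+$ and $B'=B^+$, gives
$$0\le-1+O(1/k),$$
which is false for large $k$. By Remark 2.2 and Lemma 5.2, this proves Theorem (b). ∎
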